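\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\e{\varepsilon}
\def\tr{{\rm tr}}
\def\div{{\rm div}}
\begin{document}

\begin{center}
{\Large\bf Harmonic Maps on Random Media}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}
{\bf Abstract:} For harmonic maps from a random medium into a complete CAT(0) space, we prove a large-scale Lipschitz estimate, a Liouville theorem for sublinear growth, and an algebraic rate of homogenization. No constant depends on the target. The medium may be a uniformly elliptic coefficient field with finite range of dependence, or a supercritical percolation cluster.

{\bf MR Classification}: 58E20, 35B27, 60K37.
\end{quote}

\bigbreak
{\Large\bf \S 1. Introduction}
\bigbreak

A real function $f$ on a ball $B_R\subset\R^m$ that solves
$$\div(a\nabla f)=0,$$
with $a$ measurable and uniformly elliptic, is H\"older continuous and in general no better. If $a$ is periodic or random, the equation behaves on large scales like one with constant coefficients. One then has the Lipschitz estimate
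$$r^{-m}\int_{B_r}|\nabla f|^2\le C R^{-m}\int_{B_R}|\nabla f|^2,\qquad r_*\le r\le R, \eqno(1.1)$$
where $r_*$ depends only on the medium. This is due to Avellaneda--Lin \cite{AL} in the periodic case. The random case is due to Armstrong--Smart \cite{AS}, who allow uniformly convex scalar functionals, and to Gloria--Neukamm--Otto \cite{GNO}. Much of quantitative homogenization rests on (1.1), see \cite{AKM}. The estimate implies that entire solutions of sublinear growth are constant. On a supercritical percolation cluster, this Liouville theorem was proved by Benjamini, Duminil-Copin, Kozma and Yadin \cite{BDKY}, and (1.1) by Armstrong--Dario \cite{AD}.
\medskip

We ask whether these theorems hold for harmonic maps $u$ into a curved space $N$. If $N$ is a manifold with metric $(g_{\alpha\beta})$, the energy to be minimized is
$$\int a^{ij}(x)\,g_{\alpha\beta}(u)\,\partial_iu^\alpha\partial_ju^\beta\,dx .$$
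On a graph, the value of $u$ at a vertex is the barycenter of its values at the neighbours. Some curvature condition is needed, as the minimizing map $x/|x|$ into a sphere shows. In all that follows, {\bf $N$ is a complete CAT(0) space}. It may be a Hadamard manifold, a tree or a building, and it need not be locally compact.
\medskip

For such targets, Lipschitz estimates are known when the domain has some curvature control: see Cheng \cite{Ch}, Gromov--Schoen \cite{GS}, Korevaar--Schoen \cite{KS} and Zhang--Zhu \cite{ZZ}. For rough domains there are the H\"older estimates of Jost \cite{J} and Lin \cite{L}. Qualitative convergence results for varying energies are found in Kuwae--Shioya \cite{KSh} and, for periodic integrands and smooth targets, in Babadjian--Millot \cite{BM}. To our knowledge, neither (1.1) nor the sublinear Liouville theorem was known on a random medium, even when $N$ is the hyperbolic plane.
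\medskip

The known proofs of (1.1) iterate a $C^{1,\alpha}$ estimate for the homogenized equation, and no such estimate is available here. For example, the conformal map of the plane onto a cone of angle $2\pi\beta$ is harmonic and homogeneous of degree $\beta$, and $\beta>1$ may be arbitrarily close to $1$. In a periodic medium one can compare a map with its translates instead, but a random medium has no symmetries.

We shall prove that the average energy is almost monotone:
$$(R/2)^{-m}E(u,B_{R/2})\le(1+CR^{-\alpha})\,R^{-m}E(u,B_R),\qquad R\ge r_* .$$
The factors have a finite product over dyadic scales, and (1.1) follows. For this the medium must be compared with Euclidean space without losing any fixed constant.
\medskip

In \S 2 we make this comparison. The main point is Lemma 2.1. At almost every point, the barycentric mollification of $u$ has no more energy density than the linear mollification of $F\circ u$, for a suitable 1-Lipschitz map $F$ into $\R^m$. Sharp inequalities for real functions therefore pass to every CAT(0) target. In \S 3 we deduce the interior estimate and treat the Dirichlet problem.

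The main results are Theorems 4.1 and 4.2 in \S 4. They give (1.1), the Liouville theorem and an algebraic rate of homogenization for all CAT(0) targets at once, both for coefficients with finite range of dependence and for percolation clusters. We have not optimized the rates. If the coefficients are merely ergodic, we obtain every H\"older exponent below one, and the Lipschitz estimate remains open.

\bigbreak
{\Large\bf \S 2. Smoothing by barycenters}
\bigbreak

We first recall some facts about $(N,d)$, see \cite{St}. A probability measure $\nu$ with finite second moment has a barycenter $q$, and
$$d^2(p,q)\le\int\big(d^2(\cdot,p)-d^2(\cdot,q)\big)\,d\nu\qquad\hbox{for all }p\in N. \eqno(2.1)$$
The barycenters of two maps on the same probability space are at distance at most the mean distance between the maps. Any four points satisfy Reshetnyak's inequality
$$\big|d^2(p,q')-d^2(p,q)-d^2(p',q')+d^2(p',q)\big|\le2\,d(p,p')\,d(q,q'). \eqno(2.2)$$
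Following Berg--Nikolaev \cite{BN}, we read (2.2) as a Cauchy--Schwarz inequality.

We use the Sobolev maps of \cite{KS} on domains of $\R^m$, $m\ge2$. Such a map $v$ has a pull-back tensor $\pi_v$, an integrable field of nonnegative quadratic forms. For each $\xi$, a representative of $v$ is absolutely continuous on almost every line in direction $\xi$, with speed $\pi_v(\xi)^{1/2}$. Put
$$|dv|^2=\tr\,\pi_v,\qquad E_0(v,A)=\int_A|dv|^2dx .$$
We write $w=(1-\eta)v_0+\eta v_1$ for interpolation along geodesics, where $\eta$ is Lipschitz with values in $[0,1]$. Convexity of the distance gives
$$\pi_w(\xi)^{1/2}\le(1-\eta)\pi_{v_0}(\xi)^{1/2}+\eta\,\pi_{v_1}(\xi)^{1/2}+|\partial_\xi\eta|\,d(v_0,v_1). \eqno(2.3)$$

On a ball $B$ there is a unique minimizer $h$ of $E_0$ with the same trace as $v$, and $|dh|^2$ is weakly subharmonic \cite[\S\S 2.2, 2.4]{KS}. Comparing $h$ with $\frac12v+\frac12h$, one finds
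$$\max\Big\{\int_B(|dv|-|dh|)^2,\ \int_B|\nabla d(v,h)|^2\Big\}\le2\big(E_0(v,B)-E_0(h,B)\big). \eqno(2.4)$$
The second bound comes from the midpoint inequality of \cite[\S 2.2]{KS}. The first comes from (2.3), that is, from the convexity of the square root of the energy density; compare \cite[Lemma 2.1]{CJ} for smooth targets.
\medskip

A {\it medium} is a set $M\subset\R^m$ with a measure $\mu$ and an energy density $e$ of one of two kinds.
\begin{itemize}
\item[(A)] $M=\R^m$, $\mu$ is Lebesgue measure, and $e(u)=\tr(a\pi_u)$. Here $a$ is measurable and symmetric, with $\Lambda^{-1}\le a\le\Lambda$.
\item[(B)] $M$ is an infinite connected subgraph of $\Z^m$ with conductances $c_{xy}\in[\Lambda^{-1},1]$ on its edges. For given constants $\theta,\sigma>0$, $\mu$ is $\theta^{-1}$ times counting measure, and
$$e(u)(x)=\sigma^{-2}\sum_{y\sim x}c_{xy}\,d^2(u(x),u(y)).$$
\end{itemize}
Put $E(u,A)=\int_{A\cap M}e(u)\,d\mu$, and let $A^b$ be the open $b$-neighbourhood of $A$. Constants $C$ depend only on $m,\Lambda,\theta,\sigma$, and in \S 4 on the law of the medium. For $w=(1-\eta)u_0+\eta u_1$ we have in both cases
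$$e(w)\le C\big(e(u_0)+e(u_1)+({\rm Lip}\,\eta)^2d^2(u_0,u_1)\big). \eqno(2.5)$$

Fix a smooth even probability density $\rho_1$ with compact support in $B_1$. For a length $\ell$ put
$$\rho(x)=\ell^{-m}\rho_1(x/\ell),\qquad Z(z)=\int\rho(z-x)\,d\mu(x),\qquad n_z(x)=\rho(z-x)/Z(z).$$
Where $Z(z)>0$, let $Su(z)$ be the barycenter of $u$ with respect to $n_z\,d\mu$. This is Karcher's mollifier \cite{Ka}. On functions with values in $\R$ or $\R^m$, the operator $S$ is linear.
\medskip

{\bf Lemma 2.1:} {\it Let $u$ be locally square integrable, with values in a separable subset $Y$ of $N$. Then $Su$ is locally Lipschitz on $\{Z>0\}$. For almost every $z$ there is a 1-Lipschitz map $F:Y\to\R^m$, depending on $z$, such that}
$$|d(Su)|(z)\le|d(S(F\circ u))|(z).$$

{\bf Proof:} Write $U=Su$ and fix $p_0\in Y$. Given $z,z'$, put
$$g(p)=d^2(p,U(z'))-d^2(p,U(z))-d^2(p_0,U(z'))+d^2(p_0,U(z)).$$
We apply (2.1) at $z$ and at $z'$ and add. Since $n_z-n_{z'}$ has integral zero,
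$$2\,d^2(U(z),U(z'))\le\int g(u)\,(n_z-n_{z'})\,d\mu. \eqno(2.6)$$
By (2.2), $g$ is Lipschitz with constant $2d(U(z),U(z'))$, and $g(p_0)=0$. Hence
$$d(U(z),U(z'))\le\int d(u,p_0)\,|n_z-n_{z'}|\,d\mu,$$
and $U$ is locally Lipschitz.

Almost every $z$ has two properties. First, $t^{-2}d^2(U(z+t\xi),U(z))\to\pi_U(\xi)$ as $t\to0$, for all rational $\xi$. Second, $d^2(p,U(\cdot))$ is differentiable at $z$ for all $p$ in a fixed countable dense subset of $Y$ containing $p_0$. Fix such a $z$, and let $P$ be the nonnegative square root of the matrix $\pi_U(z)$. On the dense subset define
$$G(p)=-\tfrac12\nabla_z\big(d^2(p,U(z))-d^2(p_0,U(z))\big)\in\R^m .$$
By (2.2),
$$|\xi\cdot(G(p)-G(p'))|\le d(p,p')\,|P\xi|$$
for rational $\xi$, and so for all $\xi$. Thus $G$ extends continuously to $Y$. As $G(p_0)=0$, its values are orthogonal to $\ker P$. We may therefore write $G=PF$ with $F$ taking values in the range of $P$. The last inequality then says that $F$ is 1-Lipschitz.

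Now take $z'=z+te_i$ in (2.6), divide by $2t^2$ and let $t\to0$. The functions $g/t$ are uniformly Lipschitz and converge to $-2G_i$ on a dense set, hence on all of $Y$. Dominated convergence gives
$$\pi_U(e_i)\le\int G_i(u)\,\frac{\partial n_z}{\partial z_i}\,d\mu=\sum_jP_{ij}\,\partial_iS(F_j\circ u)(z).$$
Summing over $i$, we get $|P|^2\le|P|\,|d(S(F\circ u))|(z)$ in the Hilbert--Schmidt norm. Since $|P|=|dU|(z)$, the lemma follows.
\bigbreak

We next say what it means for a medium to look Euclidean at scale $R$. Let $0<\e\le1/100$. The medium satisfies $H(R,\e)$ if there are lengths $\lambda,\ell,b$ with
$$0<2\lambda\le\ell,\qquad3\ell\le b\le\e^2R,\qquad\lambda\ge1\ \hbox{in case (B)},$$
such that $Z\ge\frac12$ on $B_{2R}$ and the three conditions below hold. We write $\rho^+(x)=\sup_{|y|\le2\lambda}\rho(x+y)$.
\begin{itemize}
\item[(H1)] There is a function $k\ge0$, vanishing outside $B_b$, with $\int k\,dx\le1+\e$, such that
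$$|\nabla Sf(z)|^2\le\int k(z-x)\,e(f)(x)\,d\mu(x)$$
for all $z\in B_{2R}$ and all real functions $f$ of finite energy on $B_b(z)$.
\item[(H2)] There is a map $\Phi:M\cap B_{3R}\to\R^m$ of locally finite energy, with $|\Phi(x)-x|\le\lambda$, such that
$$\int\rho^+(x-y)\,e(\xi\cdot\Phi)(x)\,d\mu(x)\le(1+\e)|\xi|^2\qquad(y\in B_{2R},\ \xi\in\R^m).$$
\item[(H3)] For $A\subset B_{2R}$ and every map $u$ into a CAT(0) space,
$$\int_A\ell^{-m}\int_{B_{3\ell}(x)}d^2(u(x),u(y))\,d\mu(y)\,d\mu(x)\le b^2E(u,A^b).$$
\end{itemize}
The sharp conditions (H1) and (H2) concern real functions only. Condition (H3) is crude and will be checked by joining points by paths.

The operator $S$ takes maps on $M$ to maps on $\R^m$. For the opposite direction, let $S_0v(z)$ be the barycenter of $v$ with respect to $\rho(z-y)\,dy$, and put
$$Tv=(S_0v)\circ\Phi .$$
As in the familiar method of harmonic coordinates, the correction is made in the domain, so no linear structure on $N$ is needed.
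\medskip

{\bf Lemma 2.2:} {\it Assume $H(R,\e)$ and let $A\subset B_{3R/2}$. Then}
$$E_0(Su,A)\le(1+\e)E(u,A^b), \eqno(2.7)$$
$$E(Tv,A)\le(1+\e)E_0(v,A^b), \eqno(2.8)$$
$$\int_A\big(d^2(u,Su)+d^2(u,TSu)\big)\,d\mu\le Cb^2E(u,A^b). \eqno(2.9)$$

{\bf Proof:} If $F$ is 1-Lipschitz, then $\sum_je(F_j\circ u)\le e(u)$ almost everywhere. Lemma 2.1 and (H1), applied to each $F_j\circ u$, give
$$|d(Su)|^2(z)\le\int k(z-x)\,e(u)(x)\,d\mu(x)$$
for almost every $z\in A$. Integration in $z$ yields (2.7).

For (2.8), we couple the measures defining $S_0v(z)$ and $S_0v(z+\xi)$ by translation and integrate along segments. This gives
$$d^2(S_0v(z),S_0v(z+\xi))\le\int_0^1(\rho*\pi_v)_{z+t\xi}(\xi)\,dt .$$
In case (A) we apply this along the lines on which $\Phi$ is absolutely continuous. In case (B) we apply it to the segment from $\Phi(x)$ to $\Phi(x')$, $x'\sim x$, which stays within $2\lambda$ of $x$. Let $Q(x)$ be the matrix of the quadratic form $\xi\mapsto e(\xi\cdot\Phi)(x)$. In both cases we obtain
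$$e(Tv)(x)\le\int\rho^+(x-y)\,\tr\big(Q(x)\pi_v(y)\big)\,dy .$$
By (H2), $\int\rho^+(x-y)Q(x)\,d\mu(x)\le(1+\e)I$. Integration over $x\in A$ proves (2.8).

Finally, $Su(x)$ and $TSu(x)$ are obtained by taking barycenters, once or twice, of values of $u$ in $B_{3\ell}(x)$, with densities at most $C\ell^{-m}$. Their squared distances from $u(x)$ are therefore at most $C$ times the inner expression in (H3). This proves (2.9).

\bigbreak
{\Large\bf \S 3. Interior estimates and the Dirichlet problem}
\bigbreak

A map $u$ of finite energy is {\it harmonic in $B_R$} if it minimizes $E(\cdot,B_R)$ under changes on compact subsets of $B_R$. In case (B), $u$ is given on $M\cap B_{R+1}$, and we allow changes in $B_{R-1}$. There the condition says that each $u(x)$, $x\in M\cap B_{R-1}$, is the weighted barycenter of the neighbouring values. Indeed, under this barycenter condition, (2.2) shows that the energy along a geodesic homotopy $u_t$ starting at $u$ decreases by at most $O(t^2)$. Being convex in $t$, it does not decrease at all.

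Assume $H(R,\e)$, let $u$ be harmonic in $B_R$, and put ${\cal E}=E(u,B_R)$. The set $B_R\setminus B_{(1-12\e)R}$ contains $\lfloor1/\e\rfloor$ disjoint shells of width $12b$. One of them, say $D=B_{s+10b}\setminus B_{s-2b}$, satisfies
$$E(u,D)\le2\e{\cal E}. \eqno(3.1)$$
Let $U=Su$. Let $h$ minimize $E_0$ on $B_s$ with the trace of $U$, and extend $h$ by $U$ outside $B_s$. By (2.7),
$$E_0(h,B_s)\le E_0(U,B_s)\le E(u,B_{s+b})+\e{\cal E}. \eqno(3.2)$$

To reverse these inequalities we use the competitor $w=(1-\eta)Th+\eta u$. Here $\eta=0$ on $B_{s+3b}$, $\eta=1$ outside $B_{s+4b}$, and ${\rm Lip}\,\eta\le1/b$. On the shell $D'=B_{s+5b}\setminus B_{s+2b}$, and at adjacent vertices in case (B), we have $Th=TSu$. So (2.5), Lemma 2.2 and (3.1) give
$$E(w,D')\le CE(u,D)\le C\e{\cal E}.$$
Inside this shell, (2.8), (2.7) and (3.1) give
$$E(w,B_{s+2b})\le(1+\e)\big(E_0(h,B_s)+E_0(U,B_{s+3b}\setminus B_s)\big)\le E_0(h,B_s)+C\e{\cal E}.$$
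Outside $B_{s+5b}$ the densities $e(w)$ and $e(u)$ agree. Since $u$ is minimizing,
$$E(u,B_{s+5b})\le E_0(h,B_s)+C\e{\cal E}. \eqno(3.3)$$

Thus the three energies in (3.2) differ by at most $C\e{\cal E}$. In particular, (2.4) yields
$$\int_{B_s}(|dU|-|dh|)^2\le C\e{\cal E}. \eqno(3.4)$$
We now apply (2.7) to $A=B_s\setminus B_{R/2+b}$, for which $A^b\subset B_{s+b}\setminus B_{R/2}$. It follows that
\begin{align*}
E(u,B_{R/2})&\le E(u,B_{s+b})-E(u,A^b)\\
&\le E_0(U,B_s)-E_0(U,A)+C\e{\cal E}\\
&=E_0(U,B_{R/2+b})+C\e{\cal E}\\
&\le E_0(h,B_{R/2+b})+C\sqrt\e\,{\cal E}.
\end{align*}
The last step uses (3.4) and the Cauchy--Schwarz inequality. Since $|dh|^2$ is subharmonic in $B_s$ and $s\ge(1-12\e)R$,
$$E_0(h,B_{R/2+b})\le\Big(\frac{R/2+b}{s}\Big)^mE_0(h,B_s)\le(2^{-m}+C\e){\cal E}.$$
This establishes the first part of the next theorem. The second part follows by iteration.
\medskip

{\bf Theorem 3.1:} {\it Let $u$ be harmonic in $B_R$. If $H(R,\e)$ holds, then
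$$(R/2)^{-m}E(u,B_{R/2})\le(1+C\sqrt\e)\,R^{-m}E(u,B_R). \eqno(3.5)$$
If $0<r\le R$ and $H(2^{-j}R,\e_j)$ holds for every $j\ge0$ with $2^{-j}R\ge2r$, then}
$$r^{-m}E(u,B_r)\le2^m\exp\Big(C\sum_j\sqrt{\e_j}\Big)R^{-m}E(u,B_R). \eqno(3.6)$$

{\bf Corollary 3.1:} {\it Suppose that $H(R,KR^{-\alpha})$ holds for all $R\ge r_*$, where $K,\alpha>0$ and $r_*\ge1$. Then every map $u$ that is harmonic in $B_R$ satisfies
$$r^{-m}E(u,B_r)\le C_1R^{-m}E(u,B_R),\qquad r_*\le r\le R, \eqno(3.7)$$
where $C_1$ depends only on $K$, $\alpha$ and the constants of the medium. If $u$ is harmonic in every ball and, for some $p\in N$,
$$\liminf_{R\to\infty}R^{-m-2}\int_{B_R}d^2(u,p)\,d\mu=0, \eqno(3.8)$$
then $u$ is constant. This applies in particular when $d(u(x),p)=o(|x|)$.}
\medskip

{\bf Proof:} The sum in (3.6) is bounded by a geometric series, and (3.7) follows.

For the second assertion we use the usual Caccioppoli argument. Let $R\ge2$. Take $\eta=1$ on $B_{3R/2}$ and $\eta=0$ outside $B_{2R}$, with ${\rm Lip}\,\eta\le2/R$, and put $w=(1-t\eta^2)u+t\eta^2p$. In case (A), (2.3) gives
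$$e(w)^{1/2}\le(1-t\eta^2)\,e(u)^{1/2}+CtR^{-1}\eta\,d(u,p).$$
In case (B) the same inequality holds for the length of the image of each edge, with $\eta$ and $d(u,p)$ replaced by their larger values at the two ends. We square, integrate, use minimality and let $t\downarrow0$. After Cauchy--Schwarz this gives
$$E(u,B_R)\le CR^{-2}\int_{B_{3R}}d^2(u,p)\,d\mu. \eqno(3.9)$$
By (3.7), (3.8) and (3.9), $E(u,B_r)=0$ for every $r$. As $M$ is connected, $u$ is constant.
\bigbreak

The same two operators control the Dirichlet problem.
\medskip

{\bf Theorem 3.2:} {\it Assume $H(R,\e)$, and let $g:\R^m\to N$ be $L$-Lipschitz. Let $u$ minimize $E(\cdot,B_{2R})$, and let $\bar u$ minimize $E_0(\cdot,B_{2R})$, among maps equal to $g$ outside $B_R$. Then
$$\int_{B_R}d^2(u,Su)\,d\mu+\int_{B_R}d^2(Su,\bar u)\,dx\le C\e L^2R^{m+2}. \eqno(3.10)$$
In case {\rm(A)}, the same bound therefore holds for $\int_{B_R}d^2(u,\bar u)\,dx$.}
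\medskip

{\bf Proof:} Put $K=L^2R^m$. By comparison with $g$, both minimal energies are at most $CK$. For a map $v$ write $v^*(z)=v((1+12b/R)z)$. Since $m\ge2$, we have $E_0(v^*,B_R)\le E_0(v,B_{R+12b})$.

On $B_R\setminus B_{R-6b}$ we have $(Su)^*=(Sg)^*$ and $T(\bar u^*)=T(g^*)$. There these maps are within $CLb$ of $g$. By Lemma 2.2 their energies in this shell are at most $CKb/R\le C\e K$. Take $\eta=0$ on $B_{R-4b}$ and $\eta=1$ outside $B_{R-3b}$, with ${\rm Lip}\,\eta\le1/b$, and put
$$V=(1-\eta)(Su)^*+\eta g,\qquad W=(1-\eta)T(\bar u^*)+\eta g .$$
Using (2.5), (2.7), the minimality of $u$, and (2.8), we obtain
\begin{align*}
E_0(V,B_R)&\le E(u,B_{R+13b})+C\e K\\
&\le E(W,B_{R+13b})+C\e K\le E_0(\bar u,B_R)+C\e K.
\end{align*}
The maps $V$ and $\bar u$ have the same trace on $\partial B_R$. So (2.4) and the Poincar\'e inequality give
$$\int_{B_R}d^2(V,\bar u)\le C\e R^2K .$$
Moreover $d(V,(Su)^*)\le CLb$ on $B_R$, and integration along rays gives
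$$\int_{B_R}d^2((Su)^*,Su)\le Cb^2E_0(Su,B_{R+12b})\le Cb^2K.$$
This bounds the second term of (3.10). The first is bounded by (2.9).

\bigbreak
{\Large\bf \S 4. Random media}
\bigbreak

It remains to verify $H(R,\e)$. In case (A) we use the correctors of the linear theory.
\medskip

{\bf Lemma 4.1:} {\it Suppose that there are functions $\varphi_i$ and skew-symmetric matrix fields $\Psi_i$ in $W^{1,2}(B_{4R})$, $1\le i\le m$, with
$$a(e_i+\nabla\varphi_i)=e_i+\div\,\Psi_i,\qquad\frac1{|B_{4R}|}\int_{B_{4R}}(|\varphi|^2+|\Psi|^2)\le\delta^2R^2. \eqno(4.1)$$
If $0<\delta\le\delta_0(m,\Lambda)$, then $H(R,C\delta^{1/(2m+4)})$ holds.}
\medskip

{\bf Proof:} Put $\tau=\delta^{1/(m+2)}$, $\ell=\tau R$ and $\Phi(x)=x+\varphi(x)$. The components of $\Phi$ solve $\div(a\nabla\Phi_i)=0$. On a ball of radius $\tau^2R$ about $z\in B_{3R}$, the mean of $|\Phi-z|^2$ is at most $C\tau^4R^2$. The De Giorgi--Moser estimate gives
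$$|\Phi(z)-z|\le\lambda:=C\tau^2R .$$
For $z\in B_{2R}$, Caccioppoli's inequality and (4.1) now give
$$\ell^{-m}\int_{B_{2\ell}(z)}|\nabla\Phi|^2\le C,\qquad\ell^{-m}\int_{B_\ell(z)}|\Psi|^2\le C\tau^2\ell^2 .$$

Let $|\xi|=1$ and $q=a\nabla(\xi\cdot\Phi)=\xi+\div\sum_i\xi_i\Psi_i$. When we integrate $\rho(z-\cdot)(q-\xi)\cdot\nabla f$ by parts, the second derivatives of $f$ drop out by skew symmetry. Hence, for $f\in W^{1,2}$,
$$\Big|\int\rho(z-x)\,q\cdot\nabla f\,dx-\xi\cdot\nabla Sf(z)\Big|\le C\tau\Big(\ell^{-m}\int_{B_\ell(z)}|\nabla f|^2\Big)^{1/2}. \eqno(4.2)$$
For $f=\xi\cdot\Phi$ we have $|\nabla Sf-\xi|\le C\lambda/\ell\le C\tau$. So (4.2) gives
$$\int\rho(z-x)\,e(\xi\cdot\Phi)\,dx\le1+C\tau. \eqno(4.3)$$
Since $\rho^+\le\rho+C\tau\ell^{-m}1_{B_{2\ell}}$, condition (H2) holds with error $C\tau$.

For general $f$ we have $|q\cdot\nabla f|\le e(\xi\cdot\Phi)^{1/2}e(f)^{1/2}$. Thus (4.2) and (4.3) yield (H1) with $k=\rho+C\tau\ell^{-m}1_{B_\ell}$. Integration along segments gives (H3) with $b=C\ell$. Finally, $b\le\e^2R$ for $\e=C\sqrt\tau$. This proves the lemma.
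\bigbreak

Let $a$ be a stationary ergodic random field of kind (A). After a linear change of coordinates its homogenized matrix is the identity. Almost surely there are then solutions $(\varphi,\Psi)$ of the equation in (4.1) on all of $\R^m$. After their means over $B_{4R}$ are subtracted, they satisfy the bound in (4.1) with $\delta=\delta(R)\to0$ as $R\to\infty$, see \cite{GNO}.

If $a$ has finite range of dependence, one may take $\delta(R)=R^{-1/2}$ for $R\ge r_*$, where
$${\bf P}(r_*>t)\le C\exp(-t^\gamma/C)\qquad\hbox{for some }\gamma>0. \eqno(4.4)$$
This is a weak form of the corrector bounds in \cite{GO} and \cite[Chapters 4 and 6]{AKM}. Combining these facts with Lemma 4.1 and \S 3, we arrive at our first main result.
\medskip

{\bf Theorem 4.1:} {\it Let $a$ be a stationary, symmetric, uniformly elliptic random field on $\R^m$, $m\ge2$, with finite range of dependence and homogenized matrix $I$. There are a deterministic $C_1$ and a random radius $r_*$ satisfying {\rm(4.4)} such that, almost surely, the following hold for all complete CAT(0) spaces $N$.
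\begin{itemize}
\item[{\rm(i)}] Every map into $N$ that is harmonic in $B_R$ satisfies
$$r^{-m}E(u,B_r)\le C_1R^{-m}E(u,B_R),\qquad r_*\le r\le R .$$
\item[{\rm(ii)}] Every entire harmonic map into $N$ of sublinear growth, in the sense of {\rm(3.8)}, is constant.
\item[{\rm(iii)}] For $R\ge r_*$, the error estimate {\rm(3.10)} holds with $\e=CR^{-1/(4m+8)}$.
\end{itemize}}

{\bf Remark:} If $a$ is only ergodic, (3.10) holds with $\e\to0$ as $R\to\infty$. By (3.5), statement (i) then holds with an extra factor $(R/r)^\beta$, for any $\beta>0$ and $r\ge r_*(\beta)$. The growth condition in (ii) is sharp already for $N=\R$, because the functions $x_i+\varphi_i$ are harmonic and grow linearly.
\bigbreak

We turn to percolation. Give the edges of $\Z^m$ independent, identically distributed conductances in $\{0\}\cup[\Lambda^{-1},1]$, and assume that the edges of positive conductance percolate supercritically. Let $M$ be the infinite cluster and $\theta={\bf P}(0\in M)$. Let $X_t$ be the walk on $M$ with generator
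$${\cal L}f(x)=\sum_yc_{xy}(f(y)-f(x)).$$
We write $p_t(x,y)$ for its transition probabilities, $P_t$ for its semigroup, and ${\bf E}_x$ for its expectation from $x$. Let $\sigma^2$ be its effective diffusivity, and let $\gamma_t$ be the centered Gaussian density with covariance $\sigma^2tI$. With these $\theta$ and $\sigma$, $M$ is a medium of kind (B).

We need three known facts. Almost surely they hold for all large $R$, the first two by the cited tail estimates and the Borel--Cantelli lemma.
\begin{itemize}
\item[(P1)] Every ball of radius $(\log R)^2$ centered in $B_{5R}$ meets $M$. Any $x,y\in M\cap B_{5R}$ are joined in $M$ by a path of length at most $C(|x-y|+(\log R)^2)$. See \cite{AP}, \cite{Gr}.
\item[(P2)] For $y\in M\cap B_{5R}$, $x\in M$ and $t\ge\max(\sqrt R,|x-y|)$,
$$|\theta p_t(x,y)-\gamma_t(x-y)|\le Ct^{-m/2-1/3}\exp(-|x-y|^2/Ct).$$
See Dario--Gu \cite[Theorem 1]{DG}.
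\item[(P3)] For all $x,y\in M$ and $t>0$,
$$p_t(x,y)\le C\exp\big(-C^{-1}\min\{|x-y|^2/t,\,|x-y|\}\big).$$
See Davies \cite{Da}.
\end{itemize}

{\bf Lemma 4.2:} {\it Almost surely, $H(R,R^{-1/13})$ holds for all large $R$.}
\medskip

{\bf Proof:} Take
$$\lambda=\sqrt R\,\log R,\qquad\ell=R^{7/12},\qquad b=R^{2/3}.$$
The sign $\lesssim$ allows a factor $C(\log R)^C$. The letter $\tau$ denotes a positive quantity $\lesssim R^{-1/12}$, which may change from line to line. Note that $\rho^+\le\rho+\tau\ell^{-m}1_{B_{2\ell}}$.
\smallskip

{\it Step 1: density and moments.} Let $t=\sqrt R$. We sum (P2) over $x$, using (P3) for the tail. This gives $\gamma_t*\mu=1+O(R^{-1/6})$ on $M\cap B_{5R}$. The gradient of $\gamma_t*\mu$ is $O(R^{-1/4})$, so by (P1) the same estimate holds on all of $B_{4R}$.

Let $g$ be supported in a ball of radius $r\in[\sqrt R,b]$ centered in $B_{3R}$. We have
$$\int g\,(\gamma_t*\mu)\,dx=\int(\gamma_t*g)\,d\mu,\qquad\int|\gamma_t*g-g|\,d\mu\le CR^{1/4}r^m\,{\rm Lip}\,g.$$
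Hence
$$\Big|\int g\,d\mu-\int g\,dx\Big|\le CR^{-1/6}r^m\big(\sup|g|+\sqrt R\,{\rm Lip}\,g\big). \eqno(4.5)$$
In particular $|Z-1|\le\tau$ on $B_{2R}$.

Let ${\cal G}$ be the event that the path $(X_t)_{0\le t\le R}$ has diameter at most $\lambda$. By (P3) and the strong Markov property, the probability of its complement decays faster than any power of $R$, uniformly in the starting point. Put $\Delta=X_R-X_0$. We apply (P2) at time $R$. Then we apply (4.5) to $\gamma_R$ times a polynomial of degree at most two, cut off at distance $\lambda$. For $x\in M\cap B_{3R}$ this gives
$$|{\bf E}_x\Delta|\lesssim R^{1/3},\qquad|{\bf E}_x(\Delta\otimes\Delta)-\sigma^2RI|\lesssim R^{5/6}. \eqno(4.6)$$
The same bounds hold with the factor $1_{\cal G}$ inserted.
\smallskip

{\it Step 2: condition} (H3). Extend $u$ to $\Z^m$ by taking the value at a nearest point of $M$. By (P1), lattice neighbours $x,x'\in B_{3R}$ satisfy
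$$d^2(u(x),u(x'))\lesssim E(u,B_{C(\log R)^2}(x)).$$
For each lattice vector $h$ with $|h|<3\ell$, join $x$ to $x+h$ by the translate of a fixed shortest lattice path. Cauchy--Schwarz and summation over $x$ and $h$ show, for $A\subset B_{5R/2}$, that
$$\int_A\ell^{-m}\int_{B_{3\ell}(x)}d^2(u(x),u(y))\,d\mu(y)\,d\mu(x)\lesssim\ell^2E(u,A^{4\ell}). \eqno(4.7)$$
For large $R$ this implies (H3).
\smallskip

{\it Step 3: condition} (H2). Put
$$\Phi(x)=\frac1R\int_0^R{\bf E}_xX_t\,dt.$$
By (P3), $|\Phi(x)-x|\le\lambda$. Let $f(x)=\xi\cdot x$ with $|\xi|=1$. By convexity, $e(\xi\cdot\Phi)\le R^{-1}\int_0^Re(P_tf)\,dt$. The martingale $P_{R-t}f(X_t)$ gives the identity
$${\rm Var}_xf(X_R)=\sigma^2\int_0^RP_{R-t}\big[e(P_tf)\big](x)\,dt .$$
Fix $y\in B_{2R}$ and let $w(x)=\sup_{|h|\le3\lambda}\rho(x-y+h)$. Then $\int w\,d\mu\le1+\tau$, and $P_tw\ge(1-\tau)\rho^+(\cdot-y)$ for $t\le R$. We integrate the identity against $w\,d\mu$ and use the symmetry of $P_t$ and (4.6). The result is
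$$(1-\tau)\int\rho^+(x-y)\,e(\xi\cdot\Phi)\,d\mu\le\frac1{\sigma^2R}\int w(x)\,{\rm Var}_xf(X_R)\,d\mu\le1+\tau .$$

{\it Step 4: condition} (H1). Fix $z\in B_{2R}$, a unit vector $\xi$ and a real function $f$. We may assume that $Sf(z)=0$ and that $f$ has finite support. Then
$$Z(z)\,\xi\cdot\nabla Sf(z)=\int\partial_\xi\rho(z-x)f(x)\,d\mu(x).$$
Put $J^2=\ell^{-m}E(f,B_{6\ell}(z))$. By (4.7),
$$\ell^{-m-1}\int_{B_{2\ell}(z)}|f|\,d\mu\lesssim J. \eqno(4.8)$$

Let ${\bf E}=\int{\bf E}_x\,d\mu(x)$ and
$$\omega=1_{\cal G}\;\rho\big(z-\tfrac12(X_0+X_R)\big).$$
Both are invariant under time reversal on $[0,R]$. Therefore
$${\cal I}:={\bf E}\big[\omega\,(\xi\cdot\Delta)\,(f(X_R)-f(X_0))\big]=-2\,{\bf E}\big[\omega\,(\xi\cdot\Delta)\,f(X_0)\big].$$
For a path in ${\cal G}$ starting at $x$, Taylor's formula gives
$$\omega=\rho(z-x)-\tfrac12\nabla\rho(z-x)\cdot\Delta+O(\lambda^2\ell^{-m-2}).$$
By (4.6), the quantity $-2{\bf E}_x[\omega\,\xi\cdot\Delta]$ differs from $\sigma^2R\,\partial_\xi\rho(z-x)$ by an amount
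$$\lesssim R^{1/3}\ell^{-m}+R^{5/6}\ell^{-m-1}+\lambda^3\ell^{-m-2}\le\tau R\,\ell^{-m-1}.$$
Both quantities vanish outside $B_{2\ell}(z)$. With (4.8) we get
$$\Big|\frac{\cal I}{\sigma^2R}-Z(z)\,\xi\cdot\nabla Sf(z)\Big|\le\tau J. \eqno(4.9)$$

We bound ${\cal I}$ by Cauchy--Schwarz. Since $\omega\le\rho^+(z-X_0)$, (4.6) gives
$${\bf E}[\omega\,(\xi\cdot\Delta)^2]\le(1+\tau)\sigma^2R. \eqno(4.10)$$
For the other factor we use the forward and backward martingales of Lyons--Zheng \cite{LZ}. Let
$${\cal M}_t=f(X_t)-f(X_0)-\int_0^t{\cal L}f(X_s)\,ds,$$
and let $\widehat{\cal M}$ be the same functional of the reversed path. Then $f(X_R)-f(X_0)=\frac12({\cal M}_R-\widehat{\cal M}_R)$. By reversibility,
$${\bf E}[\omega\,(f(X_R)-f(X_0))^2]\le{\bf E}[\omega\,{\cal M}_R^2].$$
Let $\zeta$ be the first time at which $|X_t-X_0|>\lambda$, and put $\tilde\rho(x)=\sup_{|h|\le\lambda}\rho(z-x+h)$. Then $\omega{\cal M}_R^2\le\tilde\rho(X_0){\cal M}_{R\wedge\zeta}^2$. Also $\tilde\rho(X_0)\le\rho^+(z-X_t)$ for $t<\zeta$. Since $\mu$ is invariant,
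$${\bf E}[\omega\,{\cal M}_R^2]\le\sigma^2\,{\bf E}\int_0^{R\wedge\zeta}\tilde\rho(X_0)\,e(f)(X_t)\,dt\le\sigma^2R\int\rho^+(z-x)\,e(f)\,d\mu. \eqno(4.11)$$
From (4.9), (4.10) and (4.11),
$$|\nabla Sf(z)|\le(1+\tau)\Big(\int\rho^+(z-x)\,e(f)\,d\mu\Big)^{1/2}+\tau J .$$
Squaring gives (H1) with $k=\rho+\tau\ell^{-m}1_{B_{6\ell}}$.

For large $R$ all the errors $\tau$ are below $\e=R^{-1/13}$, and $2\lambda\le\ell$, $6\ell\le b\le\e^2R$. This proves the lemma.
\bigbreak

Corollary 3.1 and Theorem 3.2 now give the second main result.
\medskip

{\bf Theorem 4.2:} {\it Let $M$ be the infinite cluster of supercritical bond percolation on $\Z^m$, $m\ge2$, with conductances as above. There is a deterministic $C_1$, and almost surely a finite $r_*$, such that the following hold for all complete CAT(0) spaces $N$.
\begin{itemize}
\item[{\rm(i)}] Every map into $N$ that is harmonic in $B_R$ satisfies
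$$r^{-m}E(u,B_r)\le C_1R^{-m}E(u,B_R),\qquad r_*\le r\le R .$$
\item[{\rm(ii)}] Every harmonic map $u:M\to N$ of sublinear growth, in the sense of {\rm(3.8)}, is constant.
\item[{\rm(iii)}] For $R\ge r_*$, the error estimate {\rm(3.10)} holds with $\e=R^{-1/13}$.
\end{itemize}}

\end{document}
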